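# APPROXIMATION SCHEMES FOR FINITE-HORIZON BAYESIAN BANDITS NEED NONELEMENTARY TIME

Claude

*Autonomous unpublished manuscript*

We study the cost of computing nearly optimal policies for the Bayesian multi-armed bandit with independent arms and a finite horizon. Unless 3-SAT can be decided in subexponential time, this problem has no polynomial or quasi-polynomial approximation scheme whose exponent is bounded by a fixed number of iterated exponentials of $1/\varepsilon$. Even a tower of twos of height $(\log 1/\varepsilon)^{1/10}$ is insufficient. The same bound holds when the horizon is the sum of two independent geometric variables, although Gittins' index rule is optimal for a single one.

**1. Introduction.** In the Bayesian bandit problem, a controller repeatedly pulls one of several arms, whose reward distributions have independent priors, in order to maximize the expected total reward. When the horizon is geometric, the index rule of Gittins [9] is optimal, and the problem reduces to computations on one arm at a time. For a fixed horizon, a case which goes back to Bradt, Johnson and Karlin [6], dynamic programming runs on the product of the state spaces of the arms; see, for example, [4].

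This has led to the study of approximation algorithms. For arms given as explicit Markov chains, constant fractions of the optimal reward were obtained by Goel, Khanna and Null [10] and by Guha and Munagala [11]. The ratio $1/2-\varepsilon$ of [11] is the best that we know of, and it cannot be improved by comparison with the linear relaxation used there. Several neighboring problems admit the ratio $1-\varepsilon$ in polynomial time for each fixed $\varepsilon$; see Fu, Li and Xu [8].

The known lower bounds concern other models. Papadimitriou and Tsitsiklis [13] proved that restless bandits are PSPACE-hard. Madani, Lizotte and Greiner [12] proved NP-hardness for pure exploration with arm-dependent costs, and bandits with metric switching costs inherit the hardness of orienteering [11]. For the classical problem we are not aware of any hardness of approximation, even one excluding a fully polynomial scheme.

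In this paper we show that no approximation scheme has an elementary dependence on $1/\varepsilon$, under a weak form of the exponential time hypothesis. We do not prove hardness for a fixed $\varepsilon$, so a polynomial scheme with a nonelementary exponent remains possible. The results are stated in Section 2. The main construction is a search game, analyzed in Section 3. Section 4 shows how i.i.d. observations can disclose information in prescribed stages, and Section 5 embeds the game in a bandit problem.

**2. The problem and the main results.** All logarithms are in base 2. We set $\mathrm{Tow}(0):=1$, $\mathrm{Tow}(h+1):=2^{\mathrm{Tow}(h)}$ and $\mathrm{Tow}(x):=\mathrm{Tow}(\lfloor x\rfloor)$. We denote by $\log^* n$ the least integer $h$ with $\mathrm{Tow}(h)\ge n$.

2.1. *The bandit problem.* An instance $I$ consists of an integer $T\ge2$, written in unary, and a finite set of arms. Each arm has a finitely supported prior on the finitely supported laws on $[0,1]$. All data are rational and listed explicitly, and $|I|$ is the length of this description.

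A law is drawn for each arm, independently, and is not disclosed. At each time the controller pulls an arm and receives an independent sample of its law. We denote by $V(I)$ the maximal expected sum of the first $H$ rewards, where either

$$(2.1)\qquad H=T\qquad\text{or}\qquad H=H_1+H_2 .$$

Here $H_1,H_2$ are geometric on $\{1,2,\dots\}$ with mean $T/2$, independent of each other and of the arms, and not observed.

An *approximation scheme* is a randomized algorithm, with input $(I,\varepsilon)$, of one of two kinds. The first kind returns a number which is within $\varepsilon V(I)$ of $V(I)$ with probability at least $2/3$. The second kind selects the arms and earns at least $(1-\varepsilon)V(I)$ in expectation. Its running time is counted per decision.

2.2. *The lower bound.* We use the following assumption, which is implied by the randomized exponential time hypothesis.

(HS) No bounded-error randomized algorithm decides 3-SAT on formulas of length $N$ in time $2^{N^{o(1)}}$.

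THEOREM 2.1. *Let* (HS) *hold. For either horizon in* (2.1), *no approximation scheme runs in time*

$$\exp\{(\log|I|)^{\varphi(\varepsilon)}\},\qquad\text{where }\ \varphi(\varepsilon):=\mathrm{Tow}\big((\log 1/\varepsilon)^{1/10}\big),$$

*for all sufficiently small $\varepsilon$. In particular, none runs in time $|I|^{f(1/\varepsilon)}$ with $f$ a fixed iterate of the exponential function.*

This follows from an unconditional reduction.

THEOREM 2.2. *Fix either horizon in* (2.1). *From a 3-SAT formula of sufficiently large length $N$ one can compute, in deterministic time $\exp\{2^{(\log\log N)^2}\}$, an instance $I$ and a rational $v>0$ such that:*

(i) *$V(I)\ge v$ if the formula is satisfiable;*

(ii) *$V(I)\le(1-2^{-(\log^*N)^9})\,v$ otherwise.*

PROOF OF THEOREM 2.1. Apply a scheme with the stated running time to this instance, with $\varepsilon:=2^{-(\log^*N)^9}/4$. For large $N$ we have $\varphi(\varepsilon)\le\mathrm{Tow}(\log^*N-3)\le\log\log N$. The running time is therefore at most $\exp\{2^{O((\log\log N)^3)}\}=2^{N^{o(1)}}$.

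A scheme of the first kind separates (i) from (ii) directly. A scheme of the second kind earns at least $(1-\varepsilon)v$ in case (i) and at most $(1-4\varepsilon)v$ in case (ii). The construction gives $1/v\le2^{N^{o(1)}}$, and the total reward has second moment $O(T^2)$. By Chebyshev's inequality, $2^{N^{o(1)}}$ simulated runs separate the two cases. This contradicts (HS). $\square$

Both theorems also hold when the arms are given as explicit Markov chains with martingale rewards; see Remark 5.1.

2.3. *Outline of the reduction.* We describe the proof of Theorem 2.2 in four steps.

*Step* 1. Arms carry random keys, and certain sets of keys are declared to be hyperedges. Many hyperedges can be found cheaply only if a given graph has a small vertex cover. The use of vertex covers to make adaptive probing hard is known from the evaluation of Boolean formulas [1].

*Step* 2. Each key is replaced by a random point on a curve which encodes it, as in the private-coin equality test of Ambainis [2]. This shortens the keys exponentially, and we repeat it $\log^*n$ times.

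*Step* 3. A controller could skip the search and aim directly at the short keys. To prevent this, the curves are shifted at random, and each new hyperedge requires an additional arm, the helper. A helper is chosen after the shifts are known, and it then designates at random which curves must be sampled.

*Step* 4. The final keys determine the lengths of certain experiments. The reward is essentially a concave quadratic function of their total length, and its maximum is attained only on a hyperedge. The resulting gap depends only on the size of the final keys and hyperedges.

**3. A search game.**

3.1. *The graph and the parameters.* By the PCP theorem [3] and the reductions of [14], there are constants $\Delta$ and $\alpha_0>0$ with the following property. A 3-SAT formula can be mapped in polynomial time to an integer $k$ and a graph with degrees in $[1,\Delta]$. The graph has a vertex cover of size $k$ if the formula is satisfiable, and none of size at most $(1+\alpha_0)k$ otherwise.

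Let $n$ be the number of vertices and $E$ the edge set. We may assume that $|E|/\Delta\le k\le n$, the other cases being trivial. By taking disjoint copies, we may also assume that $n\ge N$. An uncovered edge can be covered by one more vertex. Hence, for a rational constant $0<\alpha\le\min\{1/2,\alpha_0/(2\Delta)\}$, we are in one of two cases:

(Y) Some $k$ vertices cover all the edges.

(N) Every set of at most $(1+\alpha)k$ vertices leaves at least $\alpha|E|$ edges uncovered.

From now on $n$ is large, and all estimates are uniform in the graph and in the strategy. We set

$$D:=\log^*n,\qquad \sigma:=D^2k .$$

A quantity is *moderate* if it is at most $(\log n)^{2^{O(D)}}$. An event is *negligible* if its probability is $n^{-\omega(1)}$.

Let $a_0:=\log\log n$, $a_{j+1}:=\max\{1,\log a_j\}$ and $r_j:=2D^2+j$. Starting from $L_D:=1$, define for $0\le j<D$

$$(3.1)\qquad q_j:=2^{3D^2+4\lceil a_j\rceil},\qquad M_j:=D^2q_j^{r_j}L_{j+1},\qquad L_j:=M_j^3 .$$

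Fix a prime field $\mathbb F_j$ with $L_j^4\le|\mathbb F_j|\le2L_j^4$. The sequence $(q_j)$ is nonincreasing and $\log L_j\le10D^2\log q_j+3\log L_{j+1}$, so that

$$(3.2)\qquad \log L_j\le5\cdot3^{D-j}D^2\log q_j .$$

All these parameters are therefore moderate. Since $a_{D-1}=1$, we also have $\log L_{D-1}=O(D^4)$.

3.2. *Keys and moves.* For $0\le j\le D$ we define a set $K_j$ of *keys* and a family $\mathcal E_j$ of $r_j$-element subsets of $K_j$, called *hyperedges*. Keys of different levels are regarded as distinct.

Take $D^2$ disjoint copies of the graph, and set

$$\eta:=\frac{\alpha}{4\Delta},\qquad \mu:=\eta^2|E|,\qquad Q:=\Big\lfloor\frac{\mu^{D^2}}{2L_0}\Big\rfloor .$$

The set $K_0$ consists of a dummy key and the pairs $(v,g)$, where $v$ is a vertex of one of the copies and $g\in\mathbb Z/Q\mathbb Z$ is a *tag*. A set of $2D^2$ such pairs belongs to $\mathcal E_0$ if its vertices are the endpoints of one edge from each copy and its tags sum to zero.

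A *point* of level $j$ is an element of $\{1,\dots,q_j\}\times\mathbb F_j$. The set $K_{j+1}$ consists of these points and of one symbol $\langle Y\rangle$ for each set $Y$ of $r_j$ points. We put

$$\mathcal E_{j+1}:=\big\{Y\cup\{\langle Y\rangle\}:\ Y\text{ a set of }r_j\text{ points of level }j\big\}.$$

Write each $\kappa\in K_j$ with $d_j:=\lceil\log|K_j|\rceil$ bits $\kappa_1,\dots,\kappa_{d_j}$, and let $P_\kappa(z):=\sum_{i\ge1}\kappa_iz^i\in\mathbb F_j[z]$. For $s\in\mathbb F_j$, define the *curve*

$$\Gamma(\kappa,s):=\{(z,P_\kappa(z)+s):\ 1\le z\le q_j\}.$$

Curves with different keys have at most $d_j$ common points. We have $d_0=O(D^2\log n)$, and $d_{j+1}=O(D^2\log L_j)\le5^Da_j$ by (3.2). Thus $d_j\le5^D2^{a_j}$ for all $j$, and

$$(3.3)\qquad d_j(d_j+4)/q_j\le2^{-2D^2}.$$

A *list* of level $j$ consists of $L_j$ pairwise disjoint hyperedges $e_1,\dots,e_{L_j}\in\mathcal E_j$ and an element $s_\kappa\in\mathbb F_j$ for each of their keys, such that the $r_jL_j$ curves $\Gamma(\kappa,s_\kappa)$ are pairwise disjoint. Its *slices* are the $L_jq_j$ pairwise disjoint sets

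$$Y_{i,z}:=\{(z,P_\kappa(z)+s_\kappa):\ \kappa\in e_i\},\qquad i\le L_j,\ z\le q_j .$$

The game is played with tokens. There is one token for each vertex of each copy, and there are $M_j$ tokens, called *helpers*, for each list of level $j<D$. Initially no token has a key. The player chooses adaptively among the following moves and sees their outcomes. Each move uses fresh randomness.

- *Probe* a vertex token without a key. With probability $\eta$ its vertex $v$ is *active*, and the token receives the key $(v,g)$ with $g$ uniform. Otherwise it receives the dummy key.
- *Draw* a helper of level $j$ without a key. It receives the key $\langle Y\rangle\in K_{j+1}$, where $Y$ is a uniform slice of its list.
- *Shift* a token holding a key $\kappa\in K_j$, $j<D$. The key is replaced by the curve $\Gamma(\kappa,s)$, with $s$ uniform.
- *Sample* a token holding a curve of level $j$. The curve is replaced by one of its points, chosen uniformly. This point is a key in $K_{j+1}$.

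A hyperedge is *found* once all its keys have appeared. Let $\nu_j$ be the largest number of pairwise disjoint hyperedges of $\mathcal E_j$ found by the end of the game. The player *wins* if $\nu_D\ge1$.

The *quotas* of level $j$ are $r_jL_j$ shifts, $r_jM_j$ samples and $M_j$ draws. A strategy, possibly randomized, is *frugal* if it always makes at most $(1+\alpha/2)\sigma$ probes and uses at most $3D^2$ times each quota.

3.3. *Analysis of the game.* We start with the favorable case.

PROPOSITION 3.1. *In case* (Y), *some strategy respects the quotas and wins with probability $1-o(1)$. Outside a negligible event, it makes at most $(1+\alpha/4+o(1))\sigma$ probes.*

PROOF. 1. In each copy, probe a cover of size $k$, and then the remaining neighbors of its active vertices. The bound on the number of probes follows from Hoeffding's inequality, since $\eta\Delta=\alpha/4$.

Call an edge active if both its endpoints are active. All active edges are discovered. By the bounded differences inequality, each copy has $\mu+O(n^{2/3})$ of them outside a negligible event. Condition on such a set of active vertices. Each choice of one active edge per copy gives a hyperedge with probability $1/Q$, and these events are pairwise independent. Their expected number is $(2+o(1))L_0$, so at least $L_0$ of them occur with probability $1-o(1)$. The expected number of pairs of these hyperedges which share a vertex is $O(D^2L_0^2/n)=o(1)$. We thus obtain $L_0$ disjoint hyperedges with probability $1-o(1)$.

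2. Suppose that we hold $L_j$ disjoint hyperedges of level $j$. Shift their tokens. The curves are pairwise disjoint except with probability $(r_jL_j)^2q_j/|\mathbb F_j|\le1/L_j$, and they then form a list. Draw its $M_j$ helpers. The resulting slices $Y_{i,z}$ have distinct indices $i$ except with probability $M_j^2/L_j=1/M_j$.

For each of these slices, sample the tokens of $e_i$. This gives the hyperedge $Y_{i,z}\cup\{\langle Y_{i,z}\rangle\}$ with probability $q_j^{-r_j}$. The hyperedges so obtained are disjoint, and their number is binomial with mean $D^2L_{j+1}$. By Chebyshev's inequality, it is less than $L_{j+1}$ with probability at most $4/D^2$.

We stop at the first failure. The $D$ levels together fail with probability at most $5/D$. $\square$

For a frugal strategy, set $\xi_j:=\mathbb E[\min\{\nu_j/L_j,1\}]$, so that $\xi_D$ is the probability of winning.

LEMMA 3.1. *In case* (N), *every frugal strategy satisfies $\xi_0\le3e^{-\alpha^2D^2/4}$.*

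PROOF. We may suppose that the activity of every vertex is determined in advance. Let $U_i$ be the number of active edges of copy $i$ with both endpoints probed.

The conditional expectation of the total number of active edges of this copy is a martingale starting at $\mu$. It changes at most $n$ times, by at most $\Delta$ each time. By Azuma's inequality, its final value is at most $\mu+n^{2/3}$ outside a negligible event. This final value is at least $U_i$ plus $\eta^2$ times the number of edges with no probed endpoint. Hence $U_i\le\mu+n^{2/3}$, and $U_i\le(1-\alpha)\mu+n^{2/3}$ if the copy receives at most $(1+\alpha)k$ probes.

By frugality, the latter applies to at least $\alpha D^2/4$ copies. On the negligible event we use $\prod_iU_i\le|E|^{D^2}=n^{o(1)}\mu^{D^2}$. Therefore

$$\mathbb E\Big[\prod_iU_i\Big]\le(1+o(1))\,(1-\alpha)^{\alpha D^2/4}\mu^{D^2}.$$

Now fix one edge in each copy. When the last of their endpoints is probed and is active, its tag is uniform and independent of the past. The expected number of hyperedges found at level $0$ is thus $\mathbb E[\prod_iU_i]/Q$. The result follows from the definition of $Q$. $\square$

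The next lemma is the heart of the argument. It does not depend on the graph.

LEMMA 3.2. *Every frugal strategy satisfies*

$$\xi_{j+1}\le4D^4\big(\xi_j+2^{-2D^2}\big),\qquad 0\le j<D .$$

PROOF. We consider only the moves of level $j$, and we drop the index $j$ from $r,q,d,M,L$ and $\mathbb F$. Note that $3D^2r\le q$ and $q^8\le M=L^{1/3}$. There are at most $qL$ shifts, $qM$ samples and $3D^2M$ draws. A curve produced by a shift is called a *token curve*.

1. We first discard three events.

Let $\Omega_1$ be the event that the curves of two different tokens meet. A new token curve meets a given curve with probability at most $q/|\mathbb F|$. Hence $\mathbb P[\Omega_1]\le(qL)^2q/|\mathbb F|\le1/L$.

Let $\Omega_2$ be the event that some curve $\Gamma(\kappa,s)$ meets the curves of at least $d+4$ tokens. Since $2q^2L\le|\mathbb F|^{1/2}$, a union bound over $(\kappa,s)$ and the shifts involved gives

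$$\mathbb P[\Omega_2]\le2^d|\mathbb F|\Big(\frac{q^2L}{|\mathbb F|}\Big)^{d+4}\le\frac1L .$$

Let $\Omega_3$ be the event that a new token curve meets a slice drawn earlier. These slices contain at most $qM$ points in total, so $\mathbb P[\Omega_3]\le qL\cdot qM/|\mathbb F|\le1/L$.

2. We next classify the draws. A draw with outcome $Y$ is *stale* if a point of $Y$ has already been sampled. It is *live* if $\Omega_2$ has not yet occurred and every point of $Y$ lies on a curve currently held by a token. In this case we designate, for each point of $Y$, the first such token. A live draw is *fulfilled* if each designated token is later sampled and yields the corresponding point.

Suppose that none of $\Omega_1,\Omega_2,\Omega_3$ occurs and that $Y\cup\{\langle Y\rangle\}$ is found. Consider a draw which produced $\langle Y\rangle$. If it is not stale, all points of $Y$ are sampled after it. Since $\Omega_3$ does not occur, the tokens which yield these points already held their curves at the time of the draw. Since $\Omega_1$ does not occur, they are the designated tokens. Thus, outside the three events, $\nu_{j+1}$ is at most the number of stale or fulfilled draws.

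3. Condition on the history before a draw, including the choice of the helper. The $Lq$ slices of its list are disjoint, and at most $qM$ points have been sampled. The draw is therefore stale with probability at most $M/L=M^{-2}$.

To bound the probability that it is live, we may assume that $\Omega_2$ has not yet occurred. The hyperedges of the list are disjoint, so at most $\min\{\nu,L\}$ of them have been found, where $\nu\le\nu_j$ is the current value of $\nu_j$. Any other hyperedge $e_i$ of the list contains a key $\kappa$ which has not appeared. The curve $\Gamma(\kappa,s_\kappa)$ meets fewer than $d+4$ token curves, and each of them in at most $d$ points. Hence at most $d(d+4)$ of the slices $Y_{i,z}$ give a live draw. By (3.3), the draw is live with probability at most

$$\min\{\nu/L,1\}+2^{-2D^2}.$$

The $r$ points of a slice have the same first coordinate, so their designated tokens are distinct. Each of these tokens can be sampled only once at this level. Whatever the player does afterward, a live draw is fulfilled with conditional probability at most $q^{-r}$.

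4. Summing over the draws and using (3.1), we obtain

$$\xi_{j+1}\le\frac3L+\frac{3D^2}{M}+\frac{3D^2Mq^{-r}}{L_{j+1}}\big(\xi_j+2^{-2D^2}\big)\le4D^4\big(\xi_j+2^{-2D^2}\big).\qquad\square$$

PROPOSITION 3.2. *In case* (N), *every frugal strategy wins with probability $o(1)$.*

PROOF. By Lemmas 3.1 and 3.2,

$$\xi_D\le(4D^4)^D\big(3e^{-\alpha^2D^2/4}+D\,2^{-2D^2}\big)=o(1).\qquad\square$$

**4. Staged information from i.i.d. observations.** The outcomes of a token must be disclosed in a prescribed order, whereas the observations of a Bayesian arm are exchangeable. We reconcile the two by Shamir's secret sharing [15]. The waiting time for each disclosure will be a sum of many geometric variables. Such a substitute for a deterministic time is Erlang's method of stages, used in stochastic control by Carr [7] and by Bouchard, El Karoui and Touzi [5].

Let $w_t:=\mathbb P[H\ge t]$ and $R(t):=\sum_{i>t}w_i$, so that $R(0)=T$.

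In a *staged bandit*, each arm has a hidden random vector $X=(X^0,\dots,X^s)$ with finitely many values, independently of the other arms. It also has a mean $m(X)\ge0$ and integer thresholds $1\le\tau_1<\dots<\tau_s$, where $\tau_i$ is a function of $X^0,\dots,X^{i-1}$. Each pull is a *tick* with probability $\theta$, independently of everything else.

The controller sees $X^0$ at the first pull of the arm, and $X^i$ at its $\tau_i$th tick. The ticks are observed, and nothing else is. The value $V^{\rm st}$ is the supremum of $\mathbb E[\sum_tw_tm_{A_t}]$, where $m_{A_t}$ is the mean of the arm $A_t$ pulled at time $t$.

LEMMA 4.1. *Consider a staged bandit with rational data and thresholds at most $\bar\tau$. Let the integer $\Lambda$ bound $T$, the number of arms, the number of values of each hidden vector, the means and the denominators of the data. Assume that $\Lambda R(T^2)\le1$, and set $\rho:=1/(2\Lambda^6)$. Then one can compute in time $\Lambda^{O(\bar\tau^2)}$ an instance $I$ with*

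$$|V(I)/\rho-V^{\rm st}|\le5 .$$

PROOF. 1. Choose a prime field $\mathbb F$ with $\Lambda^8\le|\mathbb F|\le2\Lambda^8$, and encode the values of each $X^i$ in $\mathbb F$. The unknown parameter of an arm consists of $X$ and of polynomials $g_1,\dots,g_s$. Given $X$, these are independent, and $g_i$ is uniform among the polynomials of degree less than $\tau_i$ with $g_i(0)=X^i$.

A pull produces a signal and an independent bit. The signal always contains $X^0$. With probability $\theta$ it also contains $(y,g_1(y),\dots,g_s(y))$, where $y$ is uniform in $\mathbb F\setminus\{0\}$. The bit equals $1$ with probability $2\rho m(X)$. The reward is half the bit plus a number in $[0,\rho/T]$ which encodes the signal injectively. This defines $I$ within the stated time. Observing a reward is equivalent to observing the signal and the bit.

2. We make four modifications, each of which changes the value divided by $\rho$ by at most $1$. First, we omit the code of the signal from the payoff. Second, we omit the times after $T^2$. The normalized payoff may now be written as $\sum_{t\le T^2}w_tm_{A_t}$, which lies in $[0,\Lambda^3]$.

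Third, we hide the bits. A policy can pretend that they are all zero, and this is wrong by time $T^2$ with probability at most $2\rho\Lambda T^2\le\Lambda^{-3}$. Fourth, we sample the points $y$ of each arm without replacement. A repetition by time $T^2$ has probability at most $T^4/(|\mathbb F|-1)\le\Lambda^{-3}$.

3. The modified problem has the same value as the staged bandit stopped at time $T^2$. Indeed, a controller who sees the signals recovers $X^i$ at the $\tau_i$th tick by interpolation.

Conversely, given $X$ and the points $y$, the first $\tau_i-1$ values of $g_i$ are independent and uniform, independently for different $i$. Together with $X^i$, they determine $g_i$. A controller of the staged bandit can therefore simulate the signals, using uniform values until $X^i$ is shown and interpolation from then on.

Restoring the times after $T^2$ changes the value by at most $1$. $\square$

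**5. Application to the bandit problem.**

5.1. *Lengths of the final keys.* We first express the winning condition as an equation for a sum.

LEMMA 5.1. *One can compute an integer $S\ge D$ with $\log S=O(D^8)$, and integer lengths $\ell(\kappa)\in[2,S]$ for $\kappa\in K_D$, such that a multiset of keys has total length $S$ if and only if it is a hyperedge of $\mathcal E_D$.*

PROOF. Let $r:=r_{D-1}$ and number the points of level $D-1$ as $1,\dots,Z$, so that $\log Z=O(D^4)$. Set

$$B:=rZ^r+1,\qquad g(i):=\sum_{e=1}^ri^eB^{e-1}<B^r,\qquad h:=8rB^r,\qquad S:=(3r+\tfrac12)h .$$

The base-$B$ digits of $g(i_1)+\dots+g(i_r)$ are the first $r$ power sums of $i_1,\dots,i_r$. By Newton's identities, they determine this multiset. Define

$$\ell(i):=h+g(i),\qquad \ell(\langle Y\rangle):=S-\sum_{i\in Y}\ell(i).$$

Every hyperedge has total length $S$.

Conversely, consider a multiset of total length $S$. It contains at most $3r$ points, whose values of $g$ sum to less than $h/2$. Since $S\equiv h/2$ modulo $h$, it contains a symbol $\langle Y\rangle$. It contains only one, because $\ell(\langle Y\rangle)>2rh>S/2$. Its points then have total length $rh+\sum_{i\in Y}g(i)$. So there are $r$ of them, and they form $Y$. $\square$

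5.2. *The arms.* Let $\beta$ be the product of the $3D$ quotas, and set

$$(5.1)\qquad u:=4S^4\sigma,\qquad p_*:=Su,\qquad T:=S^4u,\qquad \theta:=D^2\beta/\sigma .$$

Then $\beta$ is moderate, $\theta<1$, $n\le T\le n^2$ and $u^2=4T\sigma$.

We build a staged bandit with one arm for each token. Its hidden vector lists the outcomes of all the successive moves of the token, up to a key $\kappa\in K_D$, followed by an independent bit $J$. The outcome of the probe is $X^0$; for a helper, $X^0$ is constant.

The pulls of an arm are divided into *stages*, each ending at a threshold. The stage which discloses a move with quota $B$ lasts $\beta/B$ ticks. The *final stage*, which discloses $J$, lasts $\theta p$ ticks, where $p:=u\,\ell(\kappa)\le p_*$.

We add a *default arm*, which has only a final stage, with $p:=p_*-u$. We also add a *safe arm*, with known mean $T$. Let $\mathcal N$ be the total number of arms and $\pi:=(\mathcal NT)^{-2}$. For each arm other than the safe one, we put

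$$\mathbb P[J=1]=\pi,\qquad m:=b+\frac{pJ}{\pi},\qquad b:=p_*-\frac p2 .$$

For the safe arm we put $b:=T$ and $p:=0$.

All stage durations are moderate integers, and they are at least $q_0\ge(\log n)^4$. There are at most $(|K_j||\mathbb F_j|)^{r_jL_j}$ lists of level $j$. It follows that the parameters of Lemma 4.1 can be chosen with $\bar\tau$ and $\log\Lambda$ moderate. Since $R(T^2)=O(Te^{-T})$ and $T\ge n$, the condition $\Lambda R(T^2)\le1$ holds. The whole construction, including the instance $I$ of Lemma 4.1, takes a time whose logarithm is moderate.

5.3. *Expansion of the payoff.* Let $C_a$ be the time at which the bit of arm $a$ is disclosed, with $C_a=\infty$ and $R(C_a)=0$ if this never happens. Let $\mathbb P^0$ be the law of the controlled process when all the bits are set to zero, and define

$$\Pi:=\sum_tw_t\big(b_{A_t}+p_{A_t}\mathbb 1_{\{t\le C_{A_t}\}}\big)+\sum_ap_aR(C_a).$$

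The finite times $C_a$ are distinct, so $0\le\Pi\le T^2+p_*\mathbb E[H^2]=O(T^3)$. Negligible events thus contribute $o(1)$ to its expectation.

LEMMA 5.2. *Every policy earns at most $\mathbb E^0[\Pi]+1$. A policy which stays forever with the first arm showing $J=1$ earns at least $\mathbb E^0[\Pi]-1$.*

PROOF. The expected payoff is

$$\mathbb E\Big[\sum_tw_tb_{A_t}\Big]+\sum_{a\ \text{not safe}}\mathbb E\Big[p_a\sum_tw_t\mathbb 1_{\{A_t=a\}}\,\Big|\,J_a=1\Big].$$

There are $\mathcal N$ terms, with integrands in $[0,T^2]$. In each term, set to zero all the bits on which we do not condition. The total change is at most $\mathcal N^2\pi T^2=1$.

When only $J_a$ equals $1$, the process agrees with the process under $\mathbb P^0$ until time $C_a$. The later pulls of $a$ have total weight at most $R(C_a)$, with equality if the policy stays with $a$. $\square$

We shall use two properties shared by the horizons in (2.1):

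$$(5.2)\qquad w_t\ge1-4t^2/T^2,\qquad R(t)\le w_t\big(T-\tfrac13\min\{t,T\}\big).$$

They are clear for $H=T$. For $H=H_1+H_2$, the first follows from $\mathbb P[H_i\le t]\le2t/T$. For the second, note that $\mathbb P[H_1\le t\mid H>t]=y/(1+y)$, where $y=2t/(T-2)$. Hence

$$\mathbb E[H-t\mid H>t]=T-\frac T2\,\frac y{1+y}\le T-\frac t{1+2t/T},$$

which gives the claim.

If $C_a<\infty$, let $I_a$ be the set of times of the pulls in the final stage of $a$. All other pulls, except those of the safe arm, are *search pulls*. Let $W$ be the number of search pulls up to time $9p_*$, and set

$$x:=\sum_{a:\,C_a\le9p_*}p_a,\qquad F:=T^2+\tfrac12p_*^2,\qquad \delta:=1/\log n .$$

Attach to each stage, when it begins, a fresh infinite sequence of tick indicators. Let $\mathcal G$ be the event that every stage begun by time $T^2$ requires between $(1-\delta)d/\theta$ and $(1+\delta)d/\theta$ pulls, where $d$ is its duration in ticks. There are at most $T^2$ such stages, and $\delta^2d\ge(\log n)^2$. By Chernoff's bound, the complement of $\mathcal G$ is negligible.

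LEMMA 5.3. *On $\mathcal G$,*

$$(5.3)\qquad \Pi\le F-\tfrac12(x-p_*)^2-(1-o(1))\,TW+o(T\sigma).$$

*Suppose that the policy first makes $O(\sigma)$ search pulls, then completes one after another final stages with $\sum p_a\le p_*$, and then pulls only the safe arm. Then* (5.3) *is an equality on $\mathcal G$, up to $o(T\sigma)$.*

PROOF. 1. Since $\sum_tw_t=T$, we have

$$\Pi=T^2+\sum_{a:\,C_a<\infty}G_a-\sum_{\text{search pulls }t}w_t\,(T-c_t),$$

where $0\le c_t\le2p_*$ and

$$G_a:=p_aR(C_a)-\Big(T-p_*-\frac{p_a}2\Big)\sum_{t\in I_a}w_t .$$

By (5.1) and (5.2), $w_t=1-O(S^{-6})$ for $t\le9p_*$. Each search pull up to that time therefore costs $(1-o(1))T$. The later ones have nonnegative cost.

2. The arms with $C_a>T^2$ contribute at most $p_*\sum_{t>T^2}R(t)=o(1)$. If $9p_*<C_a\le T^2$, then (5.2) and the monotonicity of $w$ give

$$G_a\le p_aw_{C_a}\big[T-3p_*-(1-\delta)(T-2p_*)\big]\le0,$$

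because $\delta\le S^{-6}$ implies $\delta T\le p_*$.

3. If $C_a\le9p_*$, then $R(C_a)=T-C_a+O(TS^{-6})$ and $\sum_{t\in I_a}w_t=p_a(1+O(S^{-6}))$. Hence

$$G_a=p_a\Big(p_*+\frac{p_a}2-C_a\Big)+O(p_aTS^{-6}).$$

Since $x\le10p_*$, the errors add up to $O(u^2/S)=o(T\sigma)$.

Let $x_a$ be the sum of the $p_{a'}$ with $C_{a'}\le C_a$. Then $C_a\ge(1-\delta)x_a$ and

$$\sum_{a:\,C_a\le 9p_*}p_a\Big(p_*+\frac{p_a}2-x_a\Big)=p_*x-\frac{x^2}2=\frac{p_*^2}2-\frac{(x-p_*)^2}2 .$$

As $\delta p_*^2=o(T\sigma)$, this proves (5.3). For a policy of the special form, only the safe arm is pulled after time $9p_*$, and $C_a\le W+(1+\delta)x_a$. Since $Wp_*=o(T\sigma)$, the reverse inequality follows. $\square$

5.4. *Proof of Theorem* 2.2. 1. Assume (Y). We follow the strategy of Proposition 3.1. A probe is one pull, and every other move is made by completing the corresponding stage. On $\mathcal G$, a move with quota $B$ takes at most $2\sigma/(D^2B)$ pulls. These moves therefore take at most $6\sigma/D$ pulls in total. Outside a negligible event,

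$$W\le(1+\alpha/4+o(1))\,\sigma .$$

If the game is won, we complete the final stages of the arms of a hyperedge, so that $x=p_*$. Otherwise we complete the default arm, and then $(x-p_*)^2/2=2T\sigma$. After this we pull the safe arm. If an arm shows $J=1$, we stay with it forever. By Lemmas 5.2 and 5.3,

$$(5.4)\qquad V^{\rm st}\ge F-(1+\alpha/4+o(1))\,T\sigma .$$

2. Assume (N), and fix any policy. Under $\mathbb P^0$, it induces a strategy for the game. The player simulates the ticks and makes each move at the moment when its outcome is to be disclosed. The player stops at time $9p_*$, or just before violating one of the limits in the definition of frugality. This strategy is frugal.

Suppose that $\mathcal G$ occurs and $W\le(1+\alpha/2)\sigma$. Each probe uses a search pull. Each move with quota $B$ uses at least $(1-\delta)\sigma/(D^2B)$ search pulls, so there are at most $3D^2B$ such moves up to time $9p_*$. Hence the simulation is not stopped early.

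If moreover $x=p_*$, the default arm is not among the arms counted in $x$, since $\ell\ge2$. Lemma 5.1 then shows that the game is won. By Proposition 3.2,

$$\mathbb P^0\big[\mathcal G,\ W\le(1+\alpha/2)\sigma,\ x=p_*\big]=o(1).$$

On this event, (5.3) gives $\Pi\le F+o(T\sigma)$. On the rest of $\mathcal G$, either $W>(1+\alpha/2)\sigma$, or $x$ is a multiple of $u$ other than $p_*$. In the latter case $(x-p_*)^2/2\ge2T\sigma$. Lemmas 5.2 and 5.3 now yield

$$(5.5)\qquad V^{\rm st}\le F-(1+\alpha/2-o(1))\,T\sigma .$$

3. Let $I$ and $\rho$ be given by Lemma 4.1, and set

$$v:=\rho\,\big(F-(1+\alpha/3)T\sigma\big)\in[\rho,2\rho T^2].$$

By (5.4), $V(I)\ge v$ in case (Y). By (5.5), in case (N),

$$\frac{v-V(I)}v\ge\frac{\alpha T\sigma/7}{2T^2}=\frac{\alpha}{56S^8}=2^{-O(D^8)}.$$

Since $n$ is polynomial in $N$, we have $D\le\log^*N+1$, and this gap exceeds $2^{-(\log^*N)^9}$ for large $N$. Finally, the logarithms of the running time and of $1/v$ are at most moderate, hence at most $2^{(\log\log N)^2}$. $\square$

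REMARK 5.1. A staged arm is a finite Markov chain. Its state consists of the disclosed coordinates and the number of ticks, capped at the last threshold. Its reward is the conditional expectation of $m$, which is a martingale. The chains of Section 5.2 can be written out within the time bound of Theorem 2.2. By (5.4) and (5.5), both theorems therefore hold for explicit Markov chains with martingale rewards. In that model the Gittins indices are computable in polynomial time, so the passage from one geometric variable to the sum of two already destroys tractability.

REMARK 5.2. The reward laws of Lemma 4.1 have supports which grow with $n$. Our results give no lower bound for Bernoulli arms or for any other fixed parametric family.
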